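\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition}{Definition}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathbb U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\sC}{\mathsf C}
\newcommand{\sS}{\mathsf S}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\odd}{odd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Optimal convex domains for high eigenvalues}
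\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We minimize the $n$-th Dirichlet eigenvalue of the Laplacian among all convex plane domains of unit area. The minimizers are shown to converge to a disk as $n\to\infty$, and the minimum value is $4\pi(n+\sqrt n)+o(\sqrt n)$. This confirms, for convex domains, the limiting shape suggested by Antunes and Freitas. The corresponding statement was known for Riesz means of positive order, but not for individual eigenvalues.

The proof rests on a two-term upper bound for the counting function, with the sharp perimeter term, that is uniform over convex domains. To obtain it we prove Ivrii's conjecture for every convex plane domain, with no smoothness assumption: periodic billiard trajectories have measure zero.
\end{abstract}

\maketitle

\section{\bf Introduction}

Which convex drum of unit area has the lowest $n$-th tone? For $n=1$ the answer is the disk, by the Faber--Krahn inequality. For $n=2$ it is neither a disk nor a stadium \cite{HO}, and for larger $n$ no explicit description is expected. We prove that roundness returns at high frequency: the optimal drums converge to a disk as $n\to\infty$ (Theorem~\ref{th:main}).

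To see why one should expect the disk, write $N(k,\Omega)$ for the number of Dirichlet eigenvalues of $\Omega$ not exceeding $k^2$, and $P$ for the perimeter. Weyl conjectured that
\begin{equation}\label{eq:weyl}
N(k,\Omega)=\frac{|\Omega|}{4\pi}k^2-\frac{P}{4\pi}k+o(k).
\end{equation}
At fixed area this formula rewards small perimeter.

Two obstacles separate that remark from a proof. First, the optimal domain changes with $n$, has no known uniform smoothness, and might become long and thin. Second, even for a fixed smooth domain, Ivrii's proof \cite{Iv} of \eqref{eq:weyl} assumes that periodic billiard trajectories have measure zero. His conjecture that they always do has been verified for periods three \cite{Ry} and four \cite{GK}, and for generic domains \cite{PS}. Generic results are of no use to an optimizer, and the hypothesis cannot be ignored, because a set of periodic trajectories with positive measure would add to \eqref{eq:weyl} an oscillating term of the same order as the perimeter term \cite{SV}. An oscillation of this kind is what prevents optimal right triangles from converging in the lattice point problem of Laugesen and Liu \cite[Section~9]{LL}, \cite{MS}.

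Theorem~\ref{th:count} removes the first obstacle and Theorem~\ref{th:ivrii} the second.

\subsection*{Spectral motivations and earlier results}
Antunes and Freitas \cite{AF} proved that optimal rectangles converge to a square, and suggested the disk as the natural limit for general domains. Their theorem was extended to boxes in all dimensions \cite{BG,GL} and to lattice points under concave curves \cite{LL}. If perimeter is fixed instead of area, the disk is the limit by Bucur and Freitas \cite{BF}; there the first Weyl term already decides the shape.

For convex domains of fixed area, progress has come from averaging the spectrum. Larson \cite{La} proved convergence to the disk for maximizers of Riesz means of order at least $3/2$, and Laugesen and Liu \cite{LL} pointed to order $0$ as the case needed for individual eigenvalues. Frank and Larson \cite{FL} have since reached every positive order in the plane. At order $0$ they showed that the inradius of a maximizer is much larger than the wavelength, which leaves the limiting shape undetermined.

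\subsection*{Methods and their sources}
We count eigenvalues with the boundary monodromy operator that Tang and Wang \cite{TW} introduced to prove P\'olya's inequality for simply connected plane domains. Baur \cite{Ba} turned their inequality into an identity whose remainder is a sum of eigenphases. We show that the monodromy follows the billiard map at high frequency, and so bound that sum from below.

For the billiard problem, passing from a set of positive measure to an identity between mirrors, and then complexifying, follows Glutsyuk and Kudryashov \cite{GK,G4}. See also Weinreich \cite{We} on algebraic billiard correspondences. A convex curve has too few derivatives for this passage, and we recover them from a regularity lemma in the spirit of results on measurable solutions of functional equations \cite{Ch,Pi}. Transcendental mirrors are then handled with differential forms on fields, in the manner of Ax \cite{Ax}. Algebraic mirrors are handled by Galois theory, using the solution of the polynomial Birkhoff conjecture by Bialy, Mironov and Glutsyuk \cite{BM,Gl}. The principal quoted results are stated in Appendix~\ref{app:quoted}.

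\section{\bf Assumptions and definitions}\label{sec:defs}

Throughout, $\Omega\subset\R^2$ is bounded, open and convex, with area $|\Omega|$, perimeter $P$, inradius $\rho$ and Dirichlet eigenvalues $\lambda_1(\Omega)\le\lambda_2(\Omega)\le\cdots$. Parametrize the boundary counterclockwise by arclength, as $\gamma(s)$. The tangent angle $\psi(s)$ is monotone, so the curvature $\kappa=\psi'\ge0$ exists almost everywhere.

An oriented line $\ell=(\theta,p)$ has direction $u=(\cos\theta,\sin\theta)$ and equation $x\cdot u^\perp=p$, where $u^\perp=(-\sin\theta,\cos\theta)$. Lines are measured with the form $\omega=d\theta\wedge dp$, which equals $d(u\cdot dx)$ for any choice of a point $x$ on $\ell$. A line arriving at $\gamma(s)$ with angle $\theta=\psi-\delta$, where $0<\delta<\pi$, is reflected to the line with angle $\psi+\delta$. For both lines $\omega=\sin\delta\,ds\wedge d\delta$. Thus the billiard map is defined almost everywhere and preserves measure. A trajectory has vertices $x_j=\gamma(s_j)$, and $\ell_j$ is the line from $x_j$ to $x_{j+1}$.

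Rotate $\ell_i$ about $x_i$ at unit speed. The transverse displacement $y$ of the trajectory starts with $y=0$, $y'=1$ and is linear along each segment, while $y'$ drops by $2\kappa_jy/\sin\delta_j$ at $x_j$. This is the \emph{mirror equation}. Write $J_{ij}$ for the value of $y$ at $x_j$, and call $x_i$ and $x_j$ \emph{conjugate} if $J_{ij}=0$. For $i<j<m$ we have
\begin{equation}\label{eq:jacobi}
ds_i\wedge ds_j=\pm\frac{J_{ij}}{\sin\delta_i\sin\delta_j}\,\omega,
\qquad
\frac{\partial J_{im}}{\partial\kappa_j}=-\frac{2J_{ij}J_{jm}}{\sin\delta_j}.
\end{equation}

\section{\bf Main results}

\begin{theorem}[Optimal convex domain is asymptotically a disk]\label{th:main}
As $n\to\infty$,
\[
\min\{\lambda_n(\Omega):\Omega\text{ convex},\ |\Omega|=1\}=4\pi(n+\sqrt n)+o(\sqrt n).
\]
If convex domains $\Omega_n$ of area $1$ attain the minimum, or come within $o(\sqrt n)$ of it, then after translation they converge in the Hausdorff metric to a disk of area $1$.
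\end{theorem}

Theorem~\ref{th:main} is deduced from the following estimate. Both are proved in Section~\ref{sec:count}.

\begin{theorem}[Uniform two-term upper bound]\label{th:count}
For each $\e>0$ there is a constant $C_\e$ such that every convex domain satisfies
\[
N(k,\Omega)\le\frac{|\Omega|}{4\pi}k^2-(1-\e)\frac{P}{4\pi}k
\qquad\text{whenever }k\rho\ge C_\e.
\]
\end{theorem}

The dynamical input is proved in Sections~\ref{sec:reduction}--\ref{sec:image}, independently of the spectral results.

\begin{theorem}[Periodic trajectories are negligible]\label{th:ivrii}
In every bounded convex plane domain, almost every billiard trajectory has no pair of conjugate vertices. In particular, the periodic trajectories have measure zero.
\end{theorem}

\begin{example}[Triangles and quadrilaterals]
The square and the equilateral triangle satisfy \eqref{eq:weyl}, by lattice point counting, and they minimize perimeter in their classes. Using them in place of the disk in the proof of Theorem~\ref{th:main} shows that optimal convex quadrilaterals converge to the square, and optimal triangles to the equilateral triangle. For rectangles one recovers the theorem of Antunes and Freitas.
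\end{example}

\section{\bf Proof of Theorem~\ref{th:main} and Theorem~\ref{th:count}}\label{sec:count}

In this section we assume Theorem~\ref{th:ivrii}. Let $\Pi$ be the projection of $L^2(\R/2\pi\mathbb Z,d\theta)$ onto the Hardy space $H^2$. Consider the unitary evolution
\begin{equation}\label{eq:transport}
v'(s)=-ik\,\Pi\big((\gamma'(s)\cdot u)\,v(s)\big),\qquad v(s)\in H^2,
\end{equation}
and its monodromy $V:v(0)\mapsto v(P)$. Write $V^*=e^{i\Theta}$ with $0\le\Theta<2\pi$. Theorem~\ref{th:baur} says that
\begin{equation}\label{eq:baur}
N(k,\Omega)=\frac{|\Omega|}{4\pi}k^2-\frac1{2\pi}\Tr\Theta.
\end{equation}

Let $k\to\infty$ along a sequence, with $\Omega$ allowed to depend on $k$. Put $\hat p=-ik^{-1}\partial_\theta$. For a smooth compactly supported function $a(\theta,p)$, let $\Op(a)w$ be the function whose $m$-th Fourier coefficient is that of $a(\cdot,m/k)w$. A bounded sequence $w$ \emph{lives on} a compact set $Z$ of lines if $\Op(a)w-w\to0$ whenever $a=1$ near $Z$.

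\begin{lemma}[Propagation along billiard trajectories]\label{le:prop}
Let $v$ be a solution of \eqref{eq:transport} of norm $1$, and put $w(s)=e^{ik\gamma(s)\cdot u}v(s)$.

\noindent(a) Suppose $w(s_0)$ lives on $Z$, and $\dist(\gamma(s),\ell)\ge c(1+|\gamma(s)|)$ for $\ell\in Z$ and $s\in[s_0,s_1]$, where $c>0$ is fixed and $s_1-s_0\le P$. Then $w(s_1)-w(s_0)\to0$.

\noindent(b) Suppose the curves $\gamma$ converge near $s=0$ to a convex arc that is differentiable at $0$. If for all small $s<0$ the sequence $w(s)$ lives on a line arriving transversally at that point, then for all small $s>0$ it lives on the reflected line.
\end{lemma}

\begin{proof}
Part (a). The projection in \eqref{eq:transport} discards a single Fourier mode, so
\[
w'(s)=b(s)\,e^{ik\gamma(s)\cdot u-i\theta},\qquad |b(s)|\le k.
\]
Take a real function $a$ equal to $1$ near $Z$ and supported close to $Z$. The phase $\gamma\cdot u-p\theta$ has $\theta$-derivative $\pm\dist(\gamma,\ell)$, and so integration by parts gives $\|\Op(a)w'\|\le Ck^{-1}(1+|\gamma|)^{-2}$. A convex curve has length at most $2\pi R$ inside a disk of radius $R$. Hence $\Op(a)(w(s_1)-w(s_0))\to0$. Pairing with $w(s_0)$ gives $\langle w(s_0),w(s_1)\rangle\to1$.

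\smallskip
Part (b). Normalize the limiting arc by $\gamma(0)=0$ and $\psi(0)=0$, and let the incoming line have $\theta=-\delta$. Write $\sC=\Pi\cos(\theta-\psi(s))$ and $\sS=\Pi\sin(\theta-\psi(s))$, and let $\Pi_0$ be the projection onto constants. Then $v'=-ik\sC v$, and on $H^2$ we have
\[
ik[\sC,\hat p]=\sS,\qquad ik[\sC,\sS]=\tfrac k2\Pi_0,\qquad \sC^2+\sS^2=1-\tfrac12\Pi_0,\qquad \hat p\,\Pi_0=0.
\]
Work on $[-\e,\e]$, and let $\eta$ denote any quantity that tends to zero when first $k\to\infty$ and then $\e\to0$. By convexity the total variation of $\psi$, and hence of $\sC$ and $\sS$, is $\eta$.

The sequence $v(-\e)$ lives on the point $(-\delta,p_\e)$, where $p_\e=\e\sin\delta+o(\e)$. We may discard its Fourier modes with $|m/k-p_\e|>\e^2$, since this changes the solution by $o(1)$ in norm. The quantity $\|(\sC-\cos\delta)v\|$ changes by at most the variation of $\sC$, so it remains $\eta$. Therefore
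\[
\|\sS v\|^2=\sin^2\delta-\tfrac12\|\Pi_0v\|^2+\eta.
\]
The second commutator gives $\int\|\Pi_0v\|^2\,ds=O(1/k)$. Furthermore,
\[
d\|\hat pv\|^2=2\re\langle\hat pv,\sS v\rangle\,ds,\qquad
d\re\langle\hat pv,\sS v\rangle=\|\sS v\|^2ds+\re\langle\hat pv,(d\sS)v\rangle.
\]
The first identity shows $\|\hat pv\|=O(\e)$. Integrating the second and then the first, we find
\[
\re\langle\hat pv,\sS v\rangle=s\sin^2\delta+\eta\e,\qquad
\|\hat pv\|^2=s^2\sin^2\delta+\eta\e^2.
\]
At $s=\e$ these formulas give $\|(\hat p/\e-\sS)v\|^2+\frac12\|\Pi_0v\|^2=\eta$. Hence $(\hat p/\e-\sin\theta)v$ and $(\cos\theta-\cos\delta)v$ have norm $\eta$. As $\hat p\ge0$ on $H^2$, every semiclassical measure of $v(\e)$ has all but $\eta$ of its mass where $(\theta,p/\e)$ is within $\eta$ of $(\delta,\sin\delta)$.

Thus, up to an error $\eta$ in norm, $w(\e)$ lives on a set of lines within $\eta$ of the reflected line and at positive distance from $\gamma(\e)$. That distance increases as $s$ runs from $\e$ to any fixed small value. Apply Part (a) and let $\e\to0$.
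\end{proof}

\subsection*{Proof of Theorem~\ref{th:count}}
Rescale so that $\rho=1$. By \eqref{eq:baur}, it suffices to show that every sequence with $k\to\infty$ has a subsequence on which $\Tr\Theta\ge(1-o(1))kP/2$. Extend $\Theta$ by zero to $L^2$, and fix $\varphi\in C_c^\infty(\R)$ of $L^2$-norm $1$.

Observe that if unit vectors $v\in H^2$ satisfy $\langle v,V^mv\rangle\to0$ for every $m\ge1$, then their spectral measures tend to the uniform measure on the circle, and so $\langle v,\Theta v\rangle\to\pi$.

\smallskip
Case (i): the diameters are bounded. Take $\gamma(0)=0$ and pass to a subsequence of domains converging to a convex domain. The wave packets
\[
e_\ell=k^{1/4}\varphi\big(k^{1/2}(\theta-\theta_0)\big)e^{ikp_0(\theta-\theta_0)},\qquad \ell=(\theta_0,p_0),
\]
live on $\ell$, and Plancherel's identity gives $\Tr\Theta=\frac k{2\pi}\iint\langle e_\ell,\Theta e_\ell\rangle\,d\theta_0\,dp_0$.

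Consider the lines with $p_0>0$ that meet the limiting domain. By Cauchy's formula their measure equals its perimeter, and for each of them $\Pi e_\ell-e_\ell\to0$. For almost every such line the trajectory has only regular vertices and avoids $\gamma(0)$. Its vertex parameters, lifted so that $s_0<0<s_1<s_2<\cdots$, tend to infinity by Poincar\'e recurrence. By Theorem~\ref{th:ivrii} it is not periodic.

Take $v(0)=\Pi e_\ell$. Lemma~\ref{le:prop} shows that $w(s)$ lives on $\ell_j$ when $s_j<s<s_{j+1}$. Hence $V^mv(0)$ lives on a line different from $\ell$, for each $m\ge1$. It follows that $\langle e_\ell,\Theta e_\ell\rangle\to\pi$, and Fatou's lemma completes this case.

\smallskip
Case (ii): the diameters $D$ tend to infinity. Place a diameter on $[0,D]\times\{0\}$, with $\gamma(0)=0$. Since $|\Omega|\le\rho P\le\pi D$, the longest vertical section has length between $2$ and $2\pi$. In particular $P=2D+O(1)$. For $0<\xi<1$ and $-1<\zeta<1$, define packets supported in $-\pi<\theta<0$ by
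\[
e_{\xi,\zeta}=k^{1/4}|\sin\theta|^{1/2}\varphi\big(k^{1/2}(\cos\theta-\zeta)\big)e^{ik\xi D\cos\theta}.
\]
Again $\Pi e_{\xi,\zeta}-e_{\xi,\zeta}\to0$. Plancherel's identity in the variable $\cos\theta$ gives
\[
\Tr\Theta\ge\frac{kD}{2\pi}\iint\langle e_{\xi,\zeta},\Theta e_{\xi,\zeta}\rangle\,d\xi\,d\zeta.
\]

Fix $\xi$ and $\zeta\ne0$, and move the origin to $(\xi D,0)$. Every subsequence has a further subsequence on which the domains converge locally to a horizontal strip of positive height. With $v(0)=\Pi e_{\xi,\zeta}$, the sequence $w(0)$ lives on an oblique line through the new origin. Its trajectory in the strip never repeats a line. Lemma~\ref{le:prop} applies to the successive reflections, two per circuit, because the distant parts of $\gamma$ have bounded height and so satisfy the hypothesis of Part (a). Hence $\langle e_{\xi,\zeta},\Theta e_{\xi,\zeta}\rangle\to\pi$, and Fatou's lemma gives $\Tr\Theta\ge(1-o(1))kD$. \qed

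\subsection*{Proof of Theorem~\ref{th:main}}
The disk satisfies \eqref{eq:weyl}, by \cite{KF}. Comparing with it, we see that $k^2=\lambda_n(\Omega_n)$ obeys
\begin{equation}\label{eq:compare}
4\pi n\le k^2\le4\pi(n+\sqrt n)+o(\sqrt n),
\end{equation}
where the lower bound comes from \eqref{eq:baur}.

We claim $k\rho\to\infty$ (compare \cite{FL}). Suppose $k\rho$ is bounded on a subsequence, and consider the dilated domain $k\Omega_n$ with its diameter horizontal. It has area $k^2$ and bounded height. Cut it by vertical lines a fixed distance $b$ apart, impose Neumann conditions on the cuts, and enlarge each piece to a rectangle of width $b$ and least height. By convexity the total area increases by $O(b)$. In a rectangle of height $h$, the number of eigenvalues not exceeding $1$ is at most
\[
\sum_{1\le j\le h/\pi}\Big(1+\frac b\pi\sqrt{1-\pi^2j^2/h^2}\Big)\le\frac{bh}{4\pi}\Big(\frac4b+1-c\Big).
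\]
Here $c>0$ depends only on the bound for $h$, since the square roots form a strict lower Riemann sum for a quarter disk. Taking $b=8/c$ gives $4\pi n\le(1-c/2)k^2+O(1)$, contrary to \eqref{eq:compare}.

Theorem~\ref{th:count} now gives $k^2\ge4\pi n+(1-o(1))Pk$, and the isoperimetric inequality gives $P\ge2\sqrt\pi$. With \eqref{eq:compare}, these prove the asymptotic formula and force $P\to2\sqrt\pi$. Convergence to the disk follows from Blaschke selection and uniqueness in the isoperimetric inequality. \qed

\section{\bf Proof of Theorem~\ref{th:ivrii}}\label{sec:reduction}

Eigenvalues play no further role, and we reuse $n$ for the length of a trajectory. The theorem will be reduced to the statement that mirrors cannot form a perfect image of a curve.

\begin{definition}[Formal chain]
A \emph{formal chain} consists of regular real formal curves $M_0,\dots,M_n$ based at the vertices of a polygonal path. The sides of the path have positive length and are transversal to the curves, and the reflection law holds at the \emph{interior mirrors} $M_1,\dots,M_{n-1}$. The neighboring rays form a two-parameter family, so that $x_j$, $\ell_j$ and $J_{ij}$ are power series in two variables $z_1,z_2$. The \emph{interior data} are the coordinates $u,p$ of $\ell_0$, together with the position, unit tangent, curvature and all arclength derivatives of curvature of each interior mirror at $x_j$.
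\end{definition}

\begin{proposition}[No perfect image]\label{pr:image}
Suppose a formal chain satisfies:
\begin{itemize}
\item[(H1)] $J_{ij}\ne0$ on the base path for all $i<j$ with $(i,j)\ne(0,n)$;
\item[(H2)] the base path meets each interior mirror of nonzero curvature on its concave side;
\item[(H3)] $x_0$ is algebraic over the field generated over $\C$ by the interior data.
\end{itemize}
Then $J_{0n}$ is not the zero power series.
\end{proposition}

The proof is completed in Section~\ref{sec:image}. Assuming the proposition, we prove Theorem~\ref{th:ivrii}. Derivatives on measurable sets are approximate derivatives \cite[\S3.1]{Fe}. They obey the chain rule, and an identity valid on a measurable set may be differentiated almost everywhere on that set.

Suppose $n$ is the least integer for which $J_{0n}=0$ on a set $\cA$ of positive measure. Then $n\ge2$, and by invariance of measure we may assume the inequalities in (H1) hold on $\cA$. Let $\partial$ be the vector field that rotates $\ell_0$ about $x_0$. On $\cA$ we have
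\begin{equation}\label{eq:image}
\partial x_0=\partial x_n=0,
\end{equation}
while $\partial s_j=\pm J_{0j}/\sin\delta_j\ne0$ for $0<j<n$.

The equation $J_{0n}=0$ relates the curvatures $\kappa(s_1),\dots,\kappa(s_{n-1})$ to positions and tangents, which are differentiable almost everywhere. By \eqref{eq:jacobi} and Lemma~\ref{le:regular}, the derivatives $\kappa'(s_j)$ exist almost everywhere on $\cA$. Suppose the derivatives exist up to order $m$. Then $\partial^mJ_{0n}=0$ is an analytic relation among $x_0$, $x_n$ and the interior data up to that order. It is affine in the top derivatives $\kappa^{(m)}(s_j)$, with nonzero coefficients $(\partial s_j)^m\,\partial J_{0n}/\partial\kappa_j$. So the lemma applies again. By induction, all the interior data exist almost everywhere on $\cA$.

Next we arrange (H3). The point of $\ell_0$ at distance $r$ before $x_1$ has a focal point $x'$ on $\ell_{n-1}$, given by the mirror equation. The velocity of $x'$ when $\ell_0$ rotates about the first point is a rational function of $r$ and the interior data. Its numerator $R$ vanishes at $r=|x_1-x_0|$, by \eqref{eq:image}. There are two possibilities.
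\begin{itemize}
\item If $R$ is a nonzero polynomial in $r$ on a subset of positive measure, then on a smaller such subset $|x_1-x_0|$ is a simple root of a fixed $r$-derivative of $R$.
\item Otherwise $R$ vanishes identically in $r$, almost everywhere on $\cA$. Restrict to a small subset of positive measure. Replace $x_0$ by the intersection of $\ell_0$ with a fixed transversal line passing close to $x_0$, and replace $x_n$ by the new focal point. Then \eqref{eq:image} and (H1) remain true.
\end{itemize}
In both cases, after shrinking $\cA$, the points $x_0$ and $x_n$ are analytic branches of algebraic functions of the interior data.

Now \eqref{eq:image} and all its derivatives hold almost everywhere on $\cA$. By the chain rule they are the same expressions in the interior data as they would be for smooth mirrors. Choose a point where they all hold, and take the formal mirrors having those data. For these mirrors \eqref{eq:image} is an identity of power series. Thus $x_0$ and $x_n$ trace formal curves, which are regular and transversal to the rays because $u^\perp\cdot dx=dp+(x\cdot u)\,d\theta\ne0$. Convexity gives (H2), and $J_{0n}$ vanishes identically. This contradicts Proposition~\ref{pr:image}.

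Finally, $s_n=s_0$ modulo $P$ on trajectories of period $n$, so $J_{0n}=0$ at almost all of them by \eqref{eq:jacobi}. They therefore have measure zero. \qed

\section{\bf Transcendental mirrors}\label{sec:trans}

Fix a formal chain satisfying (H1), and define $\ell_{-1}$ and $\ell_n$ by reflecting in $M_0$ and $M_n$. Embed the fraction field of $\C[[z_1,z_2]]$ in a differential closure $\U$ \cite{Ko}. We use only that $\U$ is algebraically closed, has field of constants $\C$, and contains a full set of solutions of every integrable linear differential system. Let $\cD$ be the $\U$-span of $\partial/\partial z_1$ and $\partial/\partial z_2$. When an index $j$ is understood, $\partial_s,\partial_\delta\in\cD$ refer to the coordinates $(s_j,\delta_j)$.

Call $M_j$ \emph{algebraic} if it satisfies a polynomial equation. In that case identify it with the irreducible complex curve containing it, and let $K_j=\C(x_j)$. Otherwise call $M_j$ \emph{transcendental}, and let $K_j=\ker\partial_\delta\subset\U$ be the field of all functions of $s_j$. Put
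\[
E_j=\C(\ell_j)=\C(e^{i\theta_j},p_j),\qquad F_j=K_jE_{j-1}=K_jE_j,\qquad B[a,b]=F_a\cdots F_b,
\]
with $B[a+1,a]=E_a$. By the chain rule, $B[a,b]$ is stable under differentiation with respect to the coordinates of any of its lines.

Suppose $M_j$ is transcendental. Then $F_j=K_j(e^{i\delta_j})$, and $x_j$ is a generic point of the plane. Bertini's theorem shows that $F_j$ is a regular extension of $E_{j-1}$ and of $E_j$. The tangent line is generic too, since the envelope of an algebraic family of lines is algebraic. Hence the valuation ring $\cO_j\subset F_j$ at $e^{i\delta_j}=1$ contains $E_{j-1}$ and $E_j$.

In this section $d$ denotes the K\"ahler differential of $\U$ over $\C$. Let $\cN$ be the space of $1$-forms annihilating $\cD$. Lie differentiation $L_X$ along $X\in\cD$ is a flat connection on $\cN$. Put
\[
\cN_j^0=\cN\cap K_j\,dK_j,\qquad \cN_j=\U\,\cN_j^0.
\]
The space $\cN_j$ is stable under the connection, and it is zero for algebraic $M_j$. For transcendental $M_j$ the kernel of $L_{\partial_\delta}$ on $\cN_j$ is $\cN_j^0$. With $\nu_j$ the unit normal, the form $\chi_j=\nu_j\cdot dx_j$ belongs to $\cN_j^0$, and is nonzero exactly when $M_j$ is transcendental.

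The span $\Lambda_j$ of $dE_j$ is a complement to $\cN$. Write $\nabla_jg$ for the projection of $dg$ to $\cN$ along $\Lambda_j$. If $g\in F_j$, then $\nabla_{j-1}g$ and $\nabla_jg$ lie in $F_j\cN_j^0$. For every $g\in\U$,
\begin{equation}\label{eq:jump}
\nabla_{j-1}g-\nabla_jg=2\big(g_\delta\,L_{\partial_s}\chi_j-g_s\cot\delta_j\,\chi_j\big)\in\cN_j.
\end{equation}
Indeed, the reflection law $u_j-u_{j-1}=2\sin\delta_j\,\nu_j$ shows that the forms $\omega_j=du_j\wedge dx_j\in\bigwedge^2\Lambda_j$ satisfy $\omega_j-\omega_{j-1}=d(2\sin\delta_j\,\chi_j)$. Contract with $X=(g_\delta\partial_s-g_s\partial_\delta)/\sin\delta_j$, and use $\nabla_ig=dg-\iota_X\omega_i$.

The differentials of $B[a,b]$ span $\Lambda_j\oplus(\cN_a+\dots+\cN_b)$ for any of its lines $\ell_j$. So if the sum in parentheses is direct, then $B[a,j]$ and $B[j+1,b]$ are algebraically independent over $E_j$.

\begin{proposition}[Transcendental mirrors are independent]\label{pr:free}
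If $[a,b]\ne[0,n]$, then the sum $\cN_a+\dots+\cN_b$ is direct.
\end{proposition}

\begin{proof}
For distinct $i,j\in[a,b]$, the pair $(s_i,s_j)$ is a coordinate system by (H1). The Wronskian criterion then shows that $K_i$ and $K_j$ are linearly disjoint over $\C$, and so $\cN_i\cap\cN_j=0$.

Take a shortest interval for which the sum is not direct. Let $\mathcal R\subset\bigoplus\cN_j$ be the space of tuples with sum zero. It projects injectively to $\cN_a$ and to $\cN_b$.

\smallskip
\emph{Step 1: flat relations.} The $a$-component of an element of $\mathcal R$ is a finite combination of forms killed by $L_{\partial/\partial s_b}$, and symmetrically for the $b$-component. So each element satisfies a linear ordinary differential equation in each of $s_a,s_b$, and therefore generates a finite dimensional module. Hence $\mathcal R$ has a basis of flat elements $\eta^i$. Their components $\eta^i_j$ lie in $\cN_j^0$.

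Let $\eta$ be one of them. Cartan's formula shows $d\eta_j\in\bigwedge^2\cN_j$. Fix $i<b$, and contract $\sum_jd\eta_j=0$ with a functional that is arbitrary on $\cN_i$ and vanishes on the other $\cN_j$ with $j<b$. The contraction of $d\eta_i$ then lies in $\cN_i\cap\cN_b=0$. Thus all the $\eta_j$ are closed.

\smallskip
\emph{Step 2: an additive relation.} By Theorem~\ref{th:albanese}, each nonzero $\eta_j$ is the pullback of an invariant form by a $K_j$-point of a commutative algebraic group $G_j$. The sum of these invariant forms vanishes on the Zariski closure $Z\subset\prod G_j$ of the tuple of points. It therefore vanishes on the subgroup $H$ generated by $Z-Z$, and descends to $G=(\prod G_j)/H$.

The images of the points in $G$ have constant sum. The $a$-th is nonconstant, since $\eta_a\ne0$. Choose an invariant form on $G$ that does not vanish on its $s_a$-derivative, and integrate this form along each of the points. We obtain $\phi_j\in K_j$ with
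\[
\phi_a+\dots+\phi_b=0,\qquad \phi_a'=\partial_s\phi_a\ne0.
\]

Apply $\nabla_a$ to this relation. By \eqref{eq:jump} we get an element $\sum g_i\eta^i$ of $\mathcal R$ whose end components are $\nabla_a\phi_a$ and $\nabla_{b-1}\phi_b$. Hence every $g_i$ lies in $F_a\cap F_b$. Since $u_a^\perp\cdot dx_a\in\Lambda_a$, we have
\[
\nabla_a\phi_a\in\phi_a'\cot\delta_a\,\chi_a+\cN_a^0.
\]
So some coefficient $g=g_i$ lies outside $\cO_a$. This element $g\in F_a\cap F_b$ is not algebraic over $E_a$.

\smallskip
\emph{Step 3: tangency to an intermediate mirror.} The identity
\[
\nabla_ag-\sum_{a<c<b}(\nabla_{c-1}g-\nabla_cg)-\nabla_{b-1}g=0
\]
gives another element $\sum h_i\eta^i$ of $\mathcal R$. Its $a$-component shows that $h_i\in F_a$. Fix $c\in(a,b)$ with $M_c$ transcendental, and write $\delta=\delta_c$. Then
\begin{equation}\label{eq:middle}
2\big(g_\delta\,L_{\partial_s}\chi_c-g_s\cot\delta\,\chi_c\big)=-\sum h_i\eta^i_c.
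\end{equation}
Flat forms that are independent over $\C$ are independent over $\U$. So in a suitable $K_c$-basis of $\cN_c^0$, the right side has coordinates in $B=B[a,c-1]$.

By minimality of $[a,b]$ and regularity, $B$ and $F_c$ are linearly disjoint over $E_{c-1}$. In the ring $\cO=B\otimes_{E_{c-1}}\cO_c$, the ideal $I=(\sin\delta)$ is proper, and so $I\cap B=0$. The ring contains $g$ and is stable under $\partial_s$ and $\partial_\delta$.

Equation \eqref{eq:middle} forces $g_s\in I$. In the coordinates of $\ell_{c-1}$ we have $g_s+\kappa_cg_\delta=g_p\sin\delta$, so $g_\delta\in I$ as well. Then $\partial_\delta g_s=\partial_sg_\delta\in I$, which gives $g_s\in I^2$. The left side of \eqref{eq:middle} now has coordinates in $I$. Hence both sides vanish.

All intermediate components are therefore zero, and $\nabla_ag=\nabla_{b-1}g\in\cN_a\cap\cN_b=0$. This means $dg\in\Lambda_a$, so $g$ is algebraic over $E_a$, contrary to Step 2.
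\end{proof}

\section{\bf Algebraic mirrors}\label{sec:alg}

Let $\cL=\C^*\times\C$ be the surface of complex oriented lines, with coordinates $(e^{i\theta},p)$. For a nonzero rational function $f$ on $\cL$, let $\odd(f)$ be the union of the curves along which $f$ has odd order. Write $f\equiv g$ in a field if $fg$ is a nonzero square there.

For an irreducible curve $M=\{q=0\}$ of degree at least $2$, let $D_M(\ell)$ be the discriminant of $t\mapsto q(pu^\perp+tu)$. The curve $\odd(D_M)$ consists of the tangent lines of $M$ and possibly some pencils. The intersections of $M$ with a generic unoriented line have full symmetric Galois group \cite[Chapter~III]{ACGH}. The same holds for oriented lines, since $D_M$ is not a square.

\begin{lemma}[No invariant curve of lines]\label{le:nonconic}
Let $M$ be a real formal curve lying on no line or conic. There is no algebraic curve $\mathcal C\subset\cL$, possibly reducible, such that reflection at the generic point $x$ of $M$ permutes the non-tangent lines of $\mathcal C$ through $x$.
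\end{lemma}

\begin{proof}
Let $\Psi(u,p)$ be a reduced homogeneous equation, of degree $d$, for the image of $\mathcal C$ in the dual plane. On the pencil through $x$ its zeros are simple, except perhaps at the tangent line, which is fixed by reflection. So the divisor of $G=\Psi^2/(u\cdot u)^d$ on the pencil is invariant, and $G^2$ is an even function of $\delta$. Its derivative along the family of tangent lines is therefore zero. Hence that family is algebraic, and so is $M$. By Theorem~\ref{th:glutsyuk}, $M$ is a conic, a contradiction.
\end{proof}

\subsection*{Conics}
For a real conic $M=\{q=0\}$ we have $D_M=\beta^2$, where $\beta=u\cdot\nabla q(x)$ takes opposite values at the two intersection points. Reflection at $x$ reverses $\beta$, and so preserves $D_M$. Confocal conics are those with $D_M=c\,(Q-t)$ for a common quadratic form $Q(u,p)$ and constants $c,t$.

We recall the classical Poncelet description. Over $\Bbbk=\overline{\C(Q)}$, the generic level curve of $Q$ is a double cover $v^2=\nu(z)$ of a conic in the dual plane. Here $z$ parametrizes that conic, $\nu$ is the binary quartic obtained from $u\cdot u$, and $\omega/dQ$ is a constant multiple of $dz/v$. Let $\cE$ be the smooth projective model with the poles of this form removed. Its points are lines, except for the branch points of the cover. It is a curve of genus one, except that it is one copy of $\Bbbk^*$ for parabolas and two copies for circles.

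A choice of $\beta\in\Bbbk$ selects a point of $M$ on each line. Reflection there preserves $\omega/dQ$ and each component, so it is a translation $\tau_M$ of $\cE$. The choice $-\beta$ gives $\tau_M^{-1}$. In particular, these maps commute within a confocal family. For a short chord joining parameters $y-h$ and $y+h$ on $M$, reflection at the second endpoint is
\begin{equation}\label{eq:twist}
\tau_M(y,h)=(y+2h,\,h)+O(h^2).
\end{equation}
So $\tau_M$ has infinite order, and has no periodic point on $\cE$.

\begin{lemma}[Two conic caustics cannot be matched]\label{le:conic}
If $\ell\in\cE$ and $m\ge2$, then $\ell$ and $\tau_M^m\ell$ cannot both be lines tangent to conics outside the confocal family of $M$.
\end{lemma}

\begin{proof}
Suppose they are. Parametrize $M$ by $\mathbb P^1$, and let $\tau_M^i\ell$ join $y_i$ to $y_{i+1}$. The numbers $y_{i\pm1}$ are the roots of an equation $H(y_i,\cdot\,,Q)=0$ of multidegree $(2,2,1)$. So all the $y_i$ are functions on one compact curve, with function field $\C(y_0,y_1)=\C(y_m,y_{m+1})$, on which $Q$ is nonconstant. Let $d_i=\deg y_i$.

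The chords tangent to another conic form a curve of bidegree $(2,2)$ without vertical or horizontal components. Hence $d_0=d_1\le2$ and $d_m=d_{m+1}$. In each case below the sequence $d_i$ is convex, which forces $d_0=d_1=d_2=d_3\le2$.

Suppose $M$ is a hyperbola or a noncircular ellipse. It contains no focus and no circular point at infinity, so $H(y,\cdot\,,Q)$ never vanishes identically. Gauss's lemma gives $d_{i-1}+d_{i+1}=2d_i+\deg Q$. Strict convexity is a contradiction.

Suppose $M$ is a circle. Then $y_i=y_0r^i$ with $r$ nonconstant, and $d_i=\frac12\sum|\ord y_i|$, summed over all points of the curve. Each term is convex in $i$, and so must be affine for $0\le i\le3$. At a zero of $r$ the term is nonconstant, so it reaches at least $3$. This contradicts $d_i\le2$.

Suppose $M$ is the parabola $(y,y^2)$. Then $Q$ is an affine function of $(y_0-y_1)^2/(1+(y_0+y_1)^2)$, and one finds
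\[
y_{i-1}+y_{i+1}=Ty_i,\qquad y_{i-1}y_{i+1}=y_i^2-(T-2)/4,
\]
where $T$ is a M\"obius function of $Q$. At any point, let $\pi_i\ge0$ and $o\ge0$ be the pole orders of $y_i$ and $T$. Gauss's lemma gives $\pi_{i-1}+\pi_{i+1}=\pi_i+\max(\pi_i,o)$. Again each term of $d_i=\sum\pi_i$ is convex, and so affine for $0\le i\le3$. At a pole of $T$ this implies $\pi_1\ge o>0$, whence $\max(\pi_0,\pi_2)\ge\pi_1+o$. So some $\pi_i$ is at least $3$, a contradiction.
\end{proof}

\subsection*{Galois groups along the chain}
For the rest of the section assume (H1) and (H2), that $M_0$ and $M_n$ are algebraic, and that no interior mirror is a line. Since $\cN_0=\cN_n=0$, Proposition~\ref{pr:free} gives algebraic independence along the whole chain.

Divide each interval of indices into \emph{blocks}. A block is a maximal run of confocal conics, a maximal run of one algebraic curve of degree at least $3$, or a single curve of any other kind.

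In a conic block, $Q$ has the same value on all the lines, and the field of the block is obtained from that of any one of its lines by adjoining the $\sqrt{D_{M_j}}$. By (H2), all interior occurrences of a given conic in the block have the same sign of $\beta$ on the base path, and so the same $\beta$. An interior conic block therefore acts on lines by
\begin{equation}\label{eq:block}
\prod_M\tau_M^{m_M},\qquad m_M\ge1.
\end{equation}

The \emph{steps} at the two ends of $[a,b]$ are the extensions $B[a,b]/B[a+1,b]$ and $B[a,b]/B[a,b-1]$. The step at $j$ is regular if $M_j$ is transcendental. It is trivial if $M_j$ is a line, or a conic occurring elsewhere in its block. In all other cases we call it \emph{active}. The \emph{roots} of an active step are the points of $M_j$ on the line that joins $x_j$ to the rest of the chain, omitting the neighboring vertex if its index is in $[a,b]$ and its curve is also $M_j$. Modulo squares, the discriminant of the roots is the value $D_j$ of $D_{M_j}$ on that line.

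\begin{proposition}[No hidden algebraic relations]\label{pr:galois}
For every interval $[a,b]$ the following statements hold, as do their mirror images.

\noindent(a) An active step has the full symmetric group on its roots.

\noindent(b) If both steps are active and $a,b$ are in different blocks, then their splitting fields over $B[a+1,b-1]$ are linearly disjoint.

\noindent(c) Let $0<a\le b<n$, and let $[a,r]$ be the first block. Suppose $f\in E_{a-1}$ and $g\in B[r+1,b]$ satisfy $f\equiv g$ in $B[a,b]$. If the first block is not conic, then $\odd(f)$ is empty. If it is conic, then $\odd(f)$ lies in finitely many level curves of its function $Q$.
\end{proposition}

\begin{proof}
We induct on the length of the interval. First note a consequence of (c), for $[a,b]$ and its subintervals.

\smallskip
$(*)$ \emph{Suppose the step at $a-1$ over $B[a,b]$ is active, $c$ is the last index of a block of $[a,b]$, and $D_{a-1}\equiv g$ in $B[a,b]$ for some $g\in B[c+1,b]$. Then $[a-1,c]$ is a run of confocal conics.}

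\smallskip
Indeed, (c) puts the tangents of $M_{a-1}$ in a level curve of $Q$, so $[a-1,r]$ is such a run. Suppose $c>r$. Then $g\equiv f$ in $B[r+1,b]$, where $f\in E_r$ is the product of $D_{a-1}$ with some of $D_a,\dots,D_r$. The step is active, so $\odd(f)$ still contains the tangents of $M_{a-1}$. Applying (c) to $[r+1,b]$ makes the second block confocal with the first, which is impossible.

\smallskip
Parts (a) and (b). Consider an active step at $b$. The case $a=b$ was noted above. If $b=a+1$ and $M_a=M_b$, the group is the stabilizer of one point in a symmetric group. Otherwise the step has the same roots over $B=B[a+1,b-1]$, where its group is full by induction. A trivial or regular extension $B[a,b-1]/B$ does not change the group. So it suffices to prove linear disjointness of the splitting fields when this extension is active.

If they are not disjoint, the two symmetric groups have a common nontrivial quotient, and so $D_a\equiv D_b$ in $B$. Either $b=a+1$, or $(*)$ shows that $[a,b-1]$ is a run of confocal conics. In both cases $D_b$ is equivalent in $E_{b-1}$ to a product of some $D_i$ with $a\le i<b$. Comparing odd divisors gives $M_b=M_i$ for such an $i$. Then either we are in the case already treated, or the step at $b$ is not active.

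\smallskip
Part (c). Put $F=B[a,r]$ and $Z_k=B[r+1,k]$. By Part (a), the step $Z_k/Z_{k-1}$ keeps its type and its group when $F$ is adjoined. In particular $F$ and $Z_k$ are linearly disjoint over $E_r$.

\smallskip
\emph{Case (i): the first block is not conic.} Take the least $k\ge r$ for which $f\equiv g$ in $FZ_k$ with some $g\in Z_k$. We claim $k=r$. Suppose not, and write $Y=Z_{k-1}$. The step $Z_k/Y$ cannot be trivial.

Suppose it is regular. If $g$ is not a square in $Z_k$, then $Z_k(\sqrt g)$ and $FY(\sqrt f)$ are algebraically independent but not linearly disjoint over $Y$. So $Z_k(\sqrt g)$ is not regular over $Y$, and contains a quadratic extension of $Y$. Whether or not $g$ is a square, we get $g\equiv h$ with $h\in Y$. Then $f\equiv h$ in $FY$, by regularity, contradicting minimality.

Suppose the step is active, with splitting field $S$ over $Y$. We show that $FS/S$ has no quadratic subextension. This is clear if $M_a$ is transcendental. Otherwise, suppose there is one, and take the largest $i\le r$ such that $B[i,r]S/S$ has a quadratic subextension $S'$. By Part (b) the step $B[i,r]S/B[i+1,r]S$ has full symmetric group, and so has no proper intermediate field. It is therefore quadratic, which implies $i<r$. The field $S'$ is unique, for two such fields would produce a third inside $B[i+1,r]S$. Hence $S'$ is stable under $\operatorname{Gal}(B[i,r]S/B[i,r]Y)\cong\operatorname{Gal}(S/Y)$. Its fixed field is a quadratic extension $Y(\sqrt h)$ lying in $B[i,k-1]$ but not in $B[i+1,k-1]$. Thus $D_i\equiv h$ in $B[i+1,k-1]$, contradicting (c) for that shorter interval.

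Now let $y=\sqrt{fg}\in FZ_k$. The ratio of any two conjugates of $y$ over $FY$ has its square in $S$, and so lies in $S$. Choose $w\in Z_k$ such that $y_0=\Tr_{FZ_k/FY}(wy)\ne0$. Then $y_0/y\in S$, and
\[
y_0^2/f=(y_0/y)^2g\in S\cap FY=Y.
\]
This again contradicts minimality. Hence $k=r$, so that $f(\ell_{a-1})g(\ell_r)$ is a square in $F$.

If $M=M_a$ is transcendental, its generic point is generic in the plane, and reflection there exchanges the lines of $\odd(f)$ and $\odd(g)$. Both curves are empty by Lemma~\ref{le:nonconic}.

If $M$ is algebraic, form a graph whose vertices are the irreducible curves in $\cL$. Join $C$ to $C'$ if a generic line of $C$ meets $M$ transversally at a generic point of $M$ and is reflected there into a generic line of $C'$. The graph is locally finite, and by Lemma~\ref{le:nonconic} it has no finite component. So from any component $C_0$ of $\odd(f)$ there starts an infinite path $C_0,C_1,\dots$ with distinct vertices. Lift it to a sequence of reflections. Consecutive reflection points differ, because $C_{i+1}\ne C_{i-1}$.

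Let $m=r-a+1$. Consider the variety of sequences of $m$ transversal reflections, at smooth points of $M$ with non-isotropic tangents and with consecutive points distinct. It is \'etale over its first line and over its last. By Part (a) it is irreducible, with function field $F$. Reading segments of the path forwards and backwards, we conclude that $\ord_{C_i}f$ and $\ord_{C_j}g$ have the same parity whenever $|i-j|=m$. Thus $\odd(f)$ contains the infinitely many curves $C_0,C_{2m},C_{4m},\dots$, which is absurd. So $\odd(f)$ is empty.

\smallskip
\emph{Case (ii): the first block is conic.} Let $M=M_a$, and let $\sigma\in\operatorname{Gal}(F/E_r)$ reverse $\sqrt{D_M}$ and fix the square roots for the other conics. Then $f\cdot\sigma f\in F$ is a square in $FZ_b$. Take the least $k\ge r$ for which it is a square in $FZ_k$. If $k>r$, the step at $k$ is quadratic, and $D_k\equiv f\cdot\sigma f$ in $B[a,k-1]$. It follows that $[r+1,k]$ is a run of confocal conics. This is immediate for $k=r+1$, and is the mirror image of $(*)$ otherwise. So in all cases
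\[
f\cdot\sigma f\equiv\prod_{i\in I}D_{M_i}(\ell_r)\quad\text{in }F,
\]
where the $M_i$ are conics outside the first confocal family, and $I$ may be empty.

Regard both sides as functions of $\ell_r\in\cE$. The right side does not depend on orientation, so it has even order at the branch points. Hence it has odd order only at lines tangent to the $M_i$. Let $A\subset\cE$ be the finite set where the factor $\sigma f$ has odd order. By \eqref{eq:block}, the left side has odd order on the symmetric difference of $A$ and $\tau_M^{2m_M}A$. If $A$ is nonempty, this difference contains two points of one $\tau_M^{2m_M}$-orbit, contradicting Lemma~\ref{le:conic}. So $A$ is empty, which means $Q$ is constant on each component of $\odd(f)$.
\end{proof}

\section{\bf Proof of Proposition~\ref{pr:image}}\label{sec:image}

Suppose $J_{0n}=0$ identically, so that one derivation $\partial\in\cD$ kills both $x_0$ and $x_n$.

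If an interior mirror is a line, delete it and reflect all later curves in it. This unfolding preserves the hypotheses, and the two adjacent positive lengths add. So we may assume no interior mirror is a line. We still have $n\ge2$, because $J_{01}$ is a positive length.

The point $x_n$ is the focal point of $x_0$, so by (H3) both are algebraic over the interior data. Hence $\chi_0$ and $\chi_n$ lie in $\cN_1+\dots+\cN_{n-1}$. Proposition~\ref{pr:free}, applied to $[0,n-1]$ and $[1,n]$, shows that they vanish. Thus $M_0$ and $M_n$ are algebraic, and Proposition~\ref{pr:galois} applies.

Under $\partial$ each line $\ell_j$ turns about some point $y_j$, with $y_0=x_0$. Computing backwards from $x_n$ shows that $y_j\in B[j+1,n]$. In particular the step at $0$ of $[0,n]$ is trivial.

\smallskip
\emph{Case (i): $M_1$ is not a conic.} Then $M_0$ must be a line. So $x_0\in E_0$ and $y_1\in F_1\cap B[2,n]$. This intersection equals $E_1$. For transcendental $M_1$ the reason is linear disjointness. For algebraic $M_1$, the extension $F_1/E_1$ has no proper intermediate field, and the step at $1$ of $[1,n]$ is active. Thus $y_1$ is a rational function of $\ell_1$ alone.

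Expand this identity in powers of $\delta=\delta_1$, at the generic point of $M_1$. The distance from $x_0$ to $x_1$ does not tend to zero with $\delta$. The mirror equation therefore places $y_1$ on $\ell_1$ at distance $\delta/(2\kappa)+O(\delta^2)$ beyond $x_1$. But $\ell_1$ meets $M_1$ again at distance $2\delta/\kappa+O(\delta^2)$, at angle $-\delta+O(\delta^2)$. The same identity at this second point places $y_1$ at distance $3\delta/(2\kappa)+O(\delta^2)$ beyond $x_1$, a contradiction.

\smallskip
\emph{Case (ii): $M=M_1$ is a conic.} Let $[1,r]$ be the first block of $[1,n-1]$. By \eqref{eq:block} it acts as $\mu\tau_M^m$ with $m\ge1$, where $\mu$ comes from the other conics of the block.

If $r=n-1$, then $x_n$ is a point of $M_n$ on $\mu\tau_M^m\ell_0$. If $r<n-1$, the automorphism $\sigma$ reversing $\sqrt{D_M}$ extends to $B[1,n]$ over $B[r+1,n]$. It commutes with $\partial$, normalized as rotation about $x_n$. So $\partial$ kills $\sigma x_0$, which is a point of $M_0$ on $\sigma\ell_0=\tau_M^{2m}\ell_0$.

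In either case, $x_0$ is functionally dependent on a point $x'$ where a line $\mu'\tau_M^j\ell_0$ meets an algebraic curve $M'$. Here $j\ge1$, and $\mu'$ is $\mu$ or the identity. Continue this algebraic identity to a neighborhood of a generic tangent line of $M$. Use the coordinates $(y,h)$ of \eqref{eq:twist}, with $x_1$ at parameter $y+h$.

The functions $y$ and $h^2$ are local coordinates on $\cL$. The map $\mu'$ is locally biholomorphic, preserves the tangents of $M$, and commutes with $\tau_M$. By \eqref{eq:twist} it has the form $(y,h)\mapsto(\mu_0(y),\mu_0'(y)h)+O(h^2)$. Hence along $h=0$,
\[
dx_0\parallel\begin{cases}dy&\text{if }M_0\ne M,\\ dy-dh&\text{if }M_0=M,\end{cases}
\qquad
dx'\parallel\begin{cases}dy+2j\,dh&\text{if }M'\ne M,\\ dy+(2j\pm1)\,dh&\text{if }M'=M,\end{cases}
\]
with nonzero factors of proportionality. The two differentials are independent in every case. This contradiction proves the proposition, and with it Theorems~\ref{th:main}--\ref{th:ivrii}. \qed

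\section{\bf Open problems}

Theorem~\ref{th:main} assumes convexity. Convergence to the disk among all open sets of unit area remains open. Even the leading term of that minimum is tied to P\'olya's conjecture \cite{CE}.

Our proof gives no rate of convergence, since Theorem~\ref{th:ivrii} does not bound the measure of nearly periodic trajectories. Is there a power rate, as there is for rectangles \cite{LL}?

For the Neumann problem one expects convex maximizers to approach the disk. Theorem~\ref{th:ivrii} supplies the dynamics, and the Neumann monodromy of \cite{TWN} is a natural starting point for the counting estimate. In higher dimensions both halves of the argument would need replacing.

\appendix

\section{\bf Three quoted theorems}\label{app:quoted}

The first is \cite[Theorem~1.1]{Ba}, with $\ell^2(\mathbb N_0)$ identified with $H^2$ and the shift with multiplication by $e^{i\theta}$. It builds on \cite{TW}.

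\begin{theorem}[Baur]\label{th:baur}
For every domain bounded by a rectifiable Jordan curve and every $k>0$, the operator $\Theta$ defined from \eqref{eq:transport} has finite trace, and \eqref{eq:baur} holds.
\end{theorem}

The second is the main algebro-geometric theorem of \cite{Gl}, which completes the work of \cite{BM}. It is stated there for the dual curve, in terms of rationally integrable angular billiards.

\begin{theorem}[Bialy, Mironov, Glutsyuk]\label{th:glutsyuk}
Let $M$ be an irreducible algebraic plane curve other than a line. Suppose a nonconstant function $\Psi(u,p)/(u\cdot u)^d$, with $\Psi$ homogeneous of degree $2d$, is invariant under reflection of lines at the generic point of $M$. Then $M$ is a conic.
\end{theorem}

The third is the generalized Albanese construction \cite{FW}.

\begin{theorem}\label{th:albanese}
Every closed rational $1$-form on an irreducible complex variety is the pullback of an invariant $1$-form under a rational map to a connected commutative algebraic group.
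\end{theorem}

\section{\bf A regularity lemma}

\begin{lemma}\label{le:regular}
Let $s_1,\dots,s_q$ and a vector-valued function $w$ be approximately differentiable on a measurable set $\cA\subset\R^2$, with the $ds_j$ nonzero and pairwise independent. Let $f_1,\dots,f_q$ be measurable functions of one variable. Suppose $\Phi$ is $C^1$, and that on $\cA$ we have
\[
\Phi\big(w,f_1(s_1),\dots,f_q(s_q)\big)=0,\qquad \partial\Phi/\partial f_j\ne0\quad\text{for all }j.
\]
Then at almost every point of $\cA$, each $f_j$ is approximately differentiable at $s_j$.
\end{lemma}

\begin{proof}
It suffices to prove the conclusion on a positive-measure part of any given subset of positive measure. By the theorems of Lusin and Whitney, we may assume that $\cA$ is compact, that $w$ and the $s_j$ are $C^1$, and that the $f_j(s_j)$ are continuous on $\cA$.

Fix a small $\e>0$. Magnify around a density point, translate, and multiply the $s_j$ and $f_j$ by constants. We can then arrange the following on the disk of radius $3$. Each $s_j$ is $\e$-close in $C^1$ to a linear form of norm $1$, the complement of $\cA$ has measure at most $\e^2$, and
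\begin{equation}\label{eq:linear}
\sum_j\big(1+O(\e)\big)\big(f_j(s_j(z'))-f_j(s_j(z))\big)=O(|z'-z|),\qquad z,z'\in\cA.
\end{equation}
Implied constants are independent of $\e$.

For each $j$, let $t$ be the linear coordinate orthogonal to the $j$-th form. There is $c>0$ such that $|s_i|<1$ for $i\ne j$ on the box $|s_j|\le1$, $|t|\le c$. Let $G_j$ be the set of $y\in[-1,1]$ for which the segment $s_j=y$ of this box lies in $\cA$ apart from a set of $t$-measure at most $\e$. The complement of $G_j$ has measure $O(\e)$, and $|f_j|\le B$ on $G_j$ for some $B$.

Given $r>0$, let $A<\infty$ be the least constant such that
\[
|f_j(y')-f_j(y)|\le A(|y'-y|+r)\qquad\text{for all $j$ and all }y,y'\in G_j.
\]
McShane's extension formula gives $f_j=g_j+e_j$ on $G_j$. Here $g_j$ is $A$-Lipschitz on $\R$ with $|g_j|\le B$, while $|e_j|\le\min(Ar,2B)$ and $e_j=0$ off $G_j$.

Fix $j$ and $y,y'\in G_j$, and put $h=|y'-y|$. Let $\alpha_i(t)$ and $\beta_i(t)$ be the values of $s_i$ at the points $(y,t)$ and $(y',t)$ of the box. Outside a set of $t$ of measure $O(\e)$, both points lie in $\cA$ and $\alpha_i,\beta_i\in G_i$. Integrating \eqref{eq:linear} in $t$ gives
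\[
2c\big(f_j(y')-f_j(y)\big)=-\sum_{i\ne j}\int_{-c}^c\big[g_i+e_i\big]_{\alpha_i(t)}^{\beta_i(t)}\,dt+O\big(\e A(h+r)+h\big).
\]

For $i\ne j$, the derivative $\partial_ts_i$ is within $O(\e)$ of a nonzero constant. Changing variables in the two integrals of $e_i$ shows that they cancel up to $O(\e Ar+Bh)$. The contribution of $g_i$ is $\int_y^{y'}\!\int_{-c}^c g_i'(s_i)\,\partial_ys_i\,dt\,dy$. Since $\partial_ys_i$ is a constant multiple of $\partial_ts_i$ up to $O(\e)$, this is $O(\e Ah+Bh)$.

Altogether $A\le C\e A+C(1+B)$. For small $\e$ we obtain a bound on $A$ independent of $r$, so each $f_j$ is Lipschitz on $G_j$. The set $\cA\cap\bigcap_js_j^{-1}(G_j)$ has positive measure, and the conclusion holds almost everywhere on it.
\end{proof}

\end{document}
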